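\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\mean}[2]{\langle #1\rangle_{#2}}

\title{Instantaneous loss of the density bound in compressible viscous flow with no-slip boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we prove that the barotropic compressible Navier--Stokes equations with no-slip boundary conditions do not propagate upper bounds on the density. On every smooth bounded domain in two or three dimensions, and for all admissible viscosities and increasing pressure laws, we exhibit initial densities arbitrarily close to a constant in $L^\infty$ for which every finite energy weak solution has unbounded density on every time interval $(0,T)$. The same is true for a generic continuous initial density. Smooth data that are uniformly close to equilibrium can produce arbitrarily large densities in arbitrarily short time. Hence the bounded-density theories of Hoff, Desjardins, and Danchin and Mucha have no counterpart under no-slip conditions. We regard the velocity and a total pressure, like that of poroelasticity, as a Stokes pair, and obtain from this pair a formula for the rate of compression at the wall.
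\end{abstract}

\noindent\textbf{Key words.} compressible Navier--Stokes equations, no-slip condition, total pressure, weak solutions, ill-posedness

\noindent\textbf{AMS subject classifications.} 35Q30, 35B44, 35R25, 76N10

\section{Introduction}

We study the motion of a viscous barotropic fluid in a smooth bounded domain $\Omega\subset\R^d$, $d=2,3$. The unknowns are the density $\rho\ge0$ and the velocity $u$, which satisfy
\begin{subequations}\label{eq:ns}
\begin{align}
\partial_t\rho+\Div(\rho u)&=0,\label{eq:mass}\\
\partial_t(\rho u)+\Div(\rho u\otimes u)-Lu+\nabla P(\rho)&=0\label{eq:mom}
\end{align}
\end{subequations}
in $(0,T)\times\Omega$, with the no-slip condition $u=0$ on $\partial\Omega$ and initial data $(\rho_0,u_0)$. Here $L=\mu\Delta+(\lambda+\mu)\nabla\Div$ is the Lam\'e operator with constant viscosities $\mu$ and $\lambda$, and $P$ is the pressure law. There is no external force.

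For $P(\rho)=\rho^\gamma$ with $\gamma>d/2$, global weak solutions of finite energy exist by the work of Lions~\cite{Lions} and of Feireisl, Novotn\'y and Petzeltov\'a~\cite{FNP,Feireisl}. That theory leaves open whether a bounded initial density remains bounded. The question is central to the regularity problem, because an upper bound on $\rho$ is a continuation criterion for strong solutions; see~\cite{SWZ} for $d=3$ and $\lambda<7\mu$.

In the absence of a no-slip wall, much is known for initial densities that are merely bounded. Desjardins~\cite{Desjardins} propagates the bound for a short time on the torus. Hoff propagates it for all time near equilibrium, in the whole space~\cite{Hoff95} and in a half-space with Navier slip~\cite{Hoff05}. Danchin and Mucha~\cite{DM} do so for large data on the two-dimensional torus when $\lambda$ is large. These results rest on the effective viscous flux $(\lambda+2\mu)\Div u-P(\rho)$, which solves a Poisson equation and is more regular than either of its two terms.

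The no-slip condition provides no boundary condition for this Poisson equation. To our knowledge, the results that bound the density under no-slip all use some regularity of $\rho_0$, at least near the wall; see~\cite{MN,Perepelitsa,FanLi,DT}. It has remained open whether this is necessary. The known examples of unbounded density are of a different kind. Vaigant's example~\cite{Vaigant} is driven by an unbounded force. The implosions of~\cite{MRRS,BCG} start from smooth data, but they are three-dimensional, far from equilibrium, and restricted to certain $\gamma$. The following example shows what changes at a no-slip wall.

\begin{example}\label{ex:sector}
Let $d=2$ and let $\Omega$ coincide with $\{y>0\}$ near the origin. Near the origin, let $\rho_0=\bar\rho+\delta$ in the sector $|x|<y$ and $\rho_0=\bar\rho$ outside it. Consider the velocity $w$ that balances the pressure, $Lw=\nabla P(\rho_0)$. On a torus, $(\lambda+2\mu)\Div w-P(\rho_0)$ would be constant, so $\Div w$ would be bounded. With $w=0$ on $\partial\Omega$, Lemma~\ref{lem:affine} and Proposition~\ref{prop:wall} below show that the mean of $\Div w$ over the half-disc of radius $r$ is
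\[
-\frac{2\mu\,\big(P(\bar\rho+\delta)-P(\bar\rho)\big)}{\pi(\lambda+2\mu)(\lambda+3\mu)}\,\log\frac1r+O(1).
\]
The fluid at the tip of the sector is thus compressed at an infinite rate. This does not yet decide the nonlinear problem. The flow deforms the sector at the same rate, and the deformation might stop the compression.
\end{example}

The aim of this paper is to show that the compression does not stop, and so to answer the question above in the negative. Our main result, Theorem~\ref{thm:main}, applies to every finite energy weak solution, with no assumption of symmetry, uniqueness or absence of vacuum. It has three consequences (Corollary~\ref{cor:main}). First, there are initial densities arbitrarily close to a constant in $L^\infty$ for which no solution has bounded density on any interval $(0,T)$. Second, this holds for all positive continuous initial densities outside a meagre set. Third, even for smooth data, the density cannot be bounded for any time in terms of $\|\rho_0\|_{L^\infty}$ and norms of $u_0$. Neither small energy nor large bulk viscosity helps.

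Our formulation resembles the treatment of multiple-network poroelasticity by Lee, Piersanti, Mardal and Rognes~\cite{LPMR}, which builds on~\cite{ORB,LMW}. They combine the volumetric stress and all fluid pressures into one unknown, the total pressure. The momentum balance then becomes a Stokes system, and the fluid pressures enter it only through a scalar constraint. We do the same for~\eqref{eq:mom}. The total pressure differs from the effective viscous flux only by $\mu\Div u$, but it is used differently. As the pressure in a Stokes system it needs no boundary condition of its own, and it can be computed at the wall by reciprocity with an explicit Stokes pair.

Several other ideas are borrowed. The splitting of the velocity in Section~\ref{sec:tp} follows~\cite{SWZ}, and the relative energy argument there is of the type in~\cite{FJN}. Approximating a velocity near a boundary point by a linear field with a logarithmically large coefficient goes back to Kiselev and \v Sver\'ak~\cite{KS}. Hoff and Perepelitsa~\cite{HP} studied how a corner at the boundary is deformed by such flows. Ill-posedness caused by singular integrals on $L^\infty$, and its analysis through a model that couples the scales, appear for incompressible flow in~\cite{BL,EM,ESK}.

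The paper proceeds as follows. Section~\ref{sec:prelim} fixes notation and the class of initial data. Section~\ref{sec:tp} introduces the total pressure formulation and proves an energy estimate for weak solutions with bounded density. Section~\ref{sec:wall} derives the formula for the velocity gradient at the wall. Section~\ref{sec:main} proves the main results, and Section~\ref{sec:concl} concludes.

\section{Notation and preliminaries}\label{sec:prelim}

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$. The constant $C$ may depend on $\Omega$, $\mu$, $\lambda$, $P$, $T$ and the bound $M$ introduced below, but not on the particular solution. Further dependence is stated where it occurs.

\subsection{Function spaces}
The norm of $L^p(\Omega)$ is $\|\cdot\|_p$. We abbreviate $L^p(0,t;Y)$ by $L^pY$ when the time interval is clear. We use the convention $(\nabla u)_{ik}=\partial_ku_i$, and we set
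\[
\E(u,\varphi)=\int_\Omega\mu\nabla u:\nabla\varphi+(\lambda+\mu)\Div u\,\Div\varphi .
\]
Points are written $X=(X',y)$ with $X'\in\R^{d-1}$, and $x$ is the first coordinate. We let $B_r^+=\{|X|<r,\ y>0\}$, and $\mean{g}{r}$ is the mean of $g$ over $B_r^+$.

\subsection{Parameter values}
We assume $\mu>0$ and $\lambda+\mu\ge0$, which includes the physical range $d\lambda+2\mu\ge0$. The pressure law $P\in C^1([0,\infty))$ is strictly increasing with $P(0)=0$. This covers $P=\rho^\gamma$ for every $\gamma\ge1$. We put $\Pi(\rho)=\rho\int_1^\rho P(s)s^{-2}\,ds$.

\subsection{Weak solutions}
Let $0\le\rho_0\in L^\infty(\Omega)$ and $u_0\in H^1_0(\Omega)^d$. A \emph{weak solution} on $(0,T)$ is a pair $(\rho,u)$ with $\rho\ge0$, $u\in L^2H^1_0$ and $\rho,\rho|u|^2,P(\rho),\Pi(\rho)\in L^\infty L^1$, which has the following properties. After extension by zero, \eqref{eq:mass} holds in distributions on $[0,T)\times\R^d$ with initial value $\rho_0$. Equation~\eqref{eq:mom} holds in distributions on $[0,T)\times\Omega$ with initial value $\rho_0u_0$. Finally, for a.e.\ $t$,
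\begin{equation}\label{eq:energy}
\int_\Omega\Big(\tfrac12\rho|u|^2+\Pi(\rho)\Big)(t)+\int_0^t\E(u,u)\le\int_\Omega\tfrac12\rho_0|u_0|^2+\Pi(\rho_0).
\end{equation}

Suppose that $\rho\le M$. By the theory of DiPerna and Lions~\cite{DL} (see also~\cite[Chap.~4]{Feireisl}), $\rho$ is continuous in time with values in $L^p$ for $p<\infty$, and $\rho(0)=\rho_0$. Moreover, for every $\beta\in C^1([0,M])$,
\begin{equation}\label{eq:renorm}
\partial_t\beta(\rho)+\Div(\beta(\rho)u)+(\rho\beta'(\rho)-\beta(\rho))\Div u=0\quad\text{in }(0,T)\times\R^d.
\end{equation}
This extends to $\beta=\Pi$ if we approximate $P$ by functions vanishing near $0$. Since $\rho\Pi'-\Pi=P$, inequality~\eqref{eq:energy} becomes
\begin{equation}\label{eq:kinetic}
\frac12\int_\Omega\rho|u|^2(t)+\int_0^t\E(u,u)\le\frac12\int_\Omega\rho_0|u_0|^2+\int_0^t\!\!\int_\Omega P(\rho)\Div u .
\end{equation}

\subsection{Key inequalities}
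For $g\in L^2(\Omega)$, let $Wg\in H^1_0$ solve $L(Wg)=\nabla g$. That is, $\E(Wg,\varphi)=\int g\Div\varphi$ for all $\varphi\in H^1_0$. We use the following standard estimates for the Lam\'e system on a smooth bounded domain~\cite{ADN,Acq}, which are collected in~\cite[Sect.~2]{SWZ}:
\begin{align}
\|v\|_{H^2}&\lesssim\|Lv\|_2&&\text{for }v\in H^2\cap H^1_0,\label{eq:H2}\\
\|Wg\|_{W^{1,6}}+[\nabla Wg]_{\rm BMO}&\lesssim\|g\|_\infty&&\text{for }g\in L^\infty .\label{eq:bmo}
\end{align}
Here $[\,\cdot\,]_{\rm BMO}$ is the supremum of the mean oscillations over the sets $\Omega\cap B_r(X)$, $X\in\overline\Omega$.

\subsection{Boundary charts}
Let $X_0\in\partial\Omega$, and choose an orthonormal frame whose last vector is the inner normal at $X_0$. In the corresponding coordinates centred at $X_0$, the domain is locally $\{y>h(X')\}$ with $h(0)=0$ and $\nabla h(0)=0$. The chart
\[
\Psi(X)=(X',\,y+h(X'))
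\]
preserves volume and satisfies $\nabla\Psi=I+O(|X|)$. It maps $B_r^+$ into $\Omega\cap B_{2r}(X_0)$ for $r\le r_0$. The radius $r_0<1$ and the bounds on the derivatives of $h$ do not depend on $X_0$ or on the frame.

\subsection{Initial conditions}\label{sec:data}
A \emph{profile} is an even bounded function $\theta:\R\to\R$ with $\inf\theta>0$ that is nonincreasing and nonconstant on $(0,\infty)$. An \emph{edge} $\Sigma$ is a point of $\partial\Omega$ if $d=2$, and a compact smooth arc in $\partial\Omega$ if $d=3$. In the latter case, the frame at $X_0\in\Sigma$ is always chosen with its first vector orthogonal to $\Sigma$.

\begin{definition}\label{def:wedge}
A function $0\le\rho^w\in L^\infty(\Omega)$ is a \emph{wedge density} if, for some profile $\theta$ and some edge $\Sigma$,
\[
\lim_{r\to0}\ \sup_{X_0\in\Sigma}\ \int_{B_1^+}\big|\rho^w(\Psi(rX))-\theta(x/y)\big|\,dX=0 .
\]
\end{definition}

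By scaling, $B_1^+$ may be replaced by any fixed $B_R^+$. For an example, let $\Sigma'$ be an edge and $B$ a small ball centred at a point of $\Sigma'$. Set
\begin{equation}\label{eq:W}
\mathcal W=\{X\in\Omega\cap B:\ \dist(X,\Sigma')<\sqrt2\,\dist(X,\partial\Omega)\}.
\end{equation}
Let $\Sigma=\Sigma'$ if $d=2$. If $d=3$, let $\Sigma\subset B$ be a subarc that avoids the endpoints of $\Sigma'$. After rescaling at $X_0\in\Sigma$, the two distances in~\eqref{eq:W} converge uniformly to $(x^2+y^2)^{1/2}$ and $y$. Hence, for $\bar\rho,\delta>0$, any bounded nonnegative function equal to $\bar\rho+\delta1_{\mathcal W}$ in $\Omega\cap B$ is a wedge density, with $\theta=\bar\rho+\delta1_{(-1,1)}$.

\section{A total pressure formulation for flows with bounded density}\label{sec:tp}

In this section, we rewrite the momentum balance as a Stokes system. We then show that its right-hand side is square integrable for a short time whenever the density is bounded.

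\subsection{Governing equations}
Define the total pressure $q$ and the stress $S$ by
\begin{equation}\label{eq:q}
q=(\lambda+\mu)\Div u-P(\rho),\qquad S=\mu\nabla u+qI .
\end{equation}
We split the velocity as
\begin{equation}\label{eq:split}
u=w+v,\qquad w=WP(\rho).
\end{equation}
Since $Lw=\nabla P(\rho)$, the pair $(u,q)$ satisfies
\begin{equation}\label{eq:stokes}
\Div S=\mu\Delta u+\nabla q=Lv\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
The pressure law appears only in the constraint~\eqref{eq:q}, and $Lv$ is the inertial force.

\subsection{An energy estimate}
For $t>0$, let $Y_t=L^\infty(0,t;H^1_0)\cap L^2(0,t;H^2)$. We begin with a linear lemma.

\begin{lemma}\label{lem:linear}
Let $0<\eta\le1$, and let $\omega$ be measurable on $(0,t)\times\Omega$ with $\eta\le\omega\le M+1$. For $g\in L^2L^2$ and $v_0\in H^1_0$, the problem
\[
\omega\,\partial_tv-Lv=\sqrt\omega\,g,\qquad v(0)=v_0,
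\]
has a unique solution $v\in Y_t\cap H^1L^2$. With a constant independent of $\eta$ and $t$,
\[
\|v\|_{Y_t}+\|\sqrt\omega\,\partial_tv\|_{L^2L^2}\lesssim\|v_0\|_{H^1}+\|g\|_{L^2L^2}.
\]
\end{lemma}

\begin{proof}
Multiplication by $\partial_tv$ gives $\|\sqrt\omega\,\partial_tv\|_2^2+\frac{d}{dt}\E(v,v)\le\|g\|_2^2$. The identity $Lv=\sqrt\omega(\sqrt\omega\,\partial_tv-g)$ and~\eqref{eq:H2} then give the estimate. Existence follows by the method of continuity, starting from the coefficient $\omega=1$.
\end{proof}

\begin{theorem}[Energy estimate for bounded density]\label{thm:energy}
Given $M$ and $T$, there is $T_0\in(0,T)$ with the following property. If $(\rho,u)$ is a weak solution on $(0,T)$ with $\rho\le M$ and $\|u_0\|_{H^1}\le M$, then the field $v$ in~\eqref{eq:split} satisfies $\|v\|_{Y_{T_0}}\lesssim1$.
\end{theorem}

\begin{proof}
We write $P$ for $P(\rho)$. By~\eqref{eq:kinetic} and~\eqref{eq:bmo}, $\|u\|_{L^2H^1}+\|w\|_{L^\infty W^{1,6}}\lesssim1$. For $\varphi\in H^2\cap H^1_0$ we have $-\int w\cdot L\varphi=\int P\Div\varphi$. By~\eqref{eq:renorm},
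\[
\frac{d}{dt}\int_\Omega P\Div\varphi=\int_\Omega Pu\cdot\nabla\Div\varphi+(P-\rho P')\Div u\,\Div\varphi .
\]
The right-hand side is $O(\|u\|_{H^1}\|L\varphi\|_2)$ by~\eqref{eq:H2}. Hence $\|\partial_tw\|_{L^2L^2}\lesssim1$.

Keeping $\rho$ and $w$ fixed, we solve for $0<\eta\le1$ the problem
\begin{equation}\label{eq:approx}
(\rho+\eta)\partial_tv^\eta-Lv^\eta=-\rho\,(\partial_tw+U\cdot\nabla U),\qquad U=w+v^\eta,\qquad U(0)=u_0 .
\end{equation}
We have $\|U_1\cdot\nabla U_2\|_2\le\|U_1\|_6\|\nabla U_2\|_3$, and $\|\nabla v\|_{L^2L^3}\lesssim t^{1/4}\|v\|_{Y_t}$ by interpolation. On bounded subsets of $Y_t$, the map $v^\eta\mapsto U\cdot\nabla U\in L^2L^2$ therefore has size and Lipschitz constant $O(t^{1/4})$. Lemma~\ref{lem:linear} and the contraction principle give a solution on an interval $(0,T_0)$ that does not depend on $\eta$ or on $(\rho,u)$, with
\begin{equation}\label{eq:unif}
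\|v^\eta\|_{Y_{T_0}}+\sqrt\eta\,\|\partial_tv^\eta\|_{L^2L^2}\lesssim1 .
\end{equation}

It remains to compare $u$ with $U$. We have $U\in H^1L^2\cap L^\infty H^1_0\cap L^2W^{1,6}$ and $\rho\le M$. By density, $U$ is an admissible test function in~\eqref{eq:mom}, and $|U|^2/2$ is admissible in~\eqref{eq:mass}. Combining the two resulting identities with~\eqref{eq:kinetic}, we find for $z=u-U$ and a.e.\ $t$ that
\[
\frac12\int_\Omega\rho|z|^2(t)\le\int_0^t\Big[-\E(u,z)+\int_\Omega P\Div z-\int_\Omega\rho z\cdot(\partial_tU+u\cdot\nabla U)\Big].
\]
Testing~\eqref{eq:approx} with $z$ gives
\[
\int_\Omega\rho z\cdot(\partial_tU+U\cdot\nabla U)=-\E(U,z)+\int_\Omega P\Div z-\eta\int_\Omega\partial_tv^\eta\cdot z .
\]
Consequently,
\[
\frac12\int_\Omega\rho|z|^2(t)+\int_0^t\E(z,z)\lesssim\int_0^t\big(\|\nabla U\|_3\|\sqrt\rho\,z\|_2+\eta\|\partial_tv^\eta\|_2\big)\|\nabla z\|_2 .
\]
Young's inequality, Gronwall's lemma and~\eqref{eq:unif} yield $\|z\|_{L^2H^1}^2\lesssim\eta$. Thus $v^\eta\to v$ in $L^2H^1$ as $\eta\to0$, and the bound~\eqref{eq:unif} passes to $v$.
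\end{proof}

\section{The total pressure at a no-slip wall}\label{sec:wall}

The results of this section concern a fixed time. Let $0\le\rho\le M$, $v\in H^2\cap H^1_0$ and $u=WP(\rho)+v$. Fix $X_0\in\partial\Omega$ and $N\ge1$. All errors will be measured by
\begin{equation}\label{eq:D}
D=1+\|v\|_{H^2}+\int_\Omega\frac{|\nabla^2v(X)|}{(|X-X_0|+e^{-N})^{d-1}}\,dX ,
\end{equation}
and all constants are independent of $X_0$ and $N$.

\subsection{Approximation by linear flows}
In the chart at $X_0$, set
\[
\hat\rho=\rho\circ\Psi,\qquad\hat u=(\nabla\Psi)^{-1}\,u\circ\Psi,\qquad b(r)=\mean{\partial_y\hat u}{r}\in\R^d .
\]
The field $\hat u$ vanishes on $y=0$, and $\|\hat u\|_{W^{1,6}(B_{r_0}^+)}\lesssim D$ by~\eqref{eq:bmo}. In particular, $|\hat u|\lesssim D|X|^{1/2}$. With H\"older's inequality, the function $F=|X|(1+|\nabla\hat u|)+|\hat u|$ therefore satisfies
\begin{equation}\label{eq:F}
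|\nabla\hat u-(\nabla u)\circ\Psi|\lesssim F,\qquad\mean{F}{r}\lesssim r^{1/2}D\quad(r\le r_0).
\end{equation}

\begin{lemma}\label{lem:affine}
Let $R\ge1$ and $e^{-N}\le r\le r_0/R$. With a constant that also depends on $R$,
\[
\mean{|\nabla\hat u-b(r)\otimes e_d|}{Rr}+r^{-1}\mean{|\hat u-y\,b(r)|}{Rr}\lesssim D .
\]
\end{lemma}

\begin{proof}
Put $s=Rr$. The mean oscillation of $(\nabla w)\circ\Psi$ on $B_s^+$ is $O(1)$ by~\eqref{eq:bmo}. By Poincar\'e's inequality, that of $(\nabla v)\circ\Psi$ is at most $Cs^{1-d}\int_{\Omega\cap B_{2s}(X_0)}|\nabla^2v|\lesssim D$. With~\eqref{eq:F}, we obtain $\mean{|\nabla\hat u-A|}{s}\lesssim D$ for $A=\mean{\nabla\hat u}{s}$. In particular, $|Ae_d-b(r)|\lesssim D$.

Let $\ell$ be the affine map with gradient $A$ and $\mean{\ell}{s}=\mean{\hat u}{s}$. By the Poincar\'e and trace inequalities in $W^{1,1}$, the means of $|\hat u-\ell|$ over $B_s^+$ and over its flat face are $O(sD)$. Since $\hat u=0$ on that face, $|\ell(0)|+s|Ae_i|\lesssim sD$ for $i<d$. The lemma follows.
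\end{proof}

\subsection{An auxiliary Stokes pair}
Let $G=c_d\,y/|X|^d$ be the Poisson kernel of the half-space, so that $\int G(X',y)\,dX'=1$. Let $\Gamma$ be the multiple of the fundamental solution of $\Delta$ with $\partial_y\Gamma=G$. Fix $j\in\{1,\dots,d\}$ and define
\begin{equation}\label{eq:pair}
u^*=G\,e_j-c\,y\,\nabla\partial_j\Gamma,\qquad q^*=2\mu c\,\partial_jG,\qquad c=\frac{\lambda+\mu}{\lambda+3\mu}.
\end{equation}
These functions are smooth away from the origin and homogeneous of degrees $1-d$ and $-d$. The field $u^*$ vanishes on $y=0$ away from the origin. Since $\Gamma$ is harmonic, $\Delta u^*=-2c\nabla\partial_jG$. Thus the stress $S^*=\mu\nabla u^*+q^*I$ satisfies
\begin{equation}\label{eq:pairprop}
\Div S^*=0,\qquad\Div u^*=(1-c)\,\partial_jG,\qquad q^*=(\lambda+\mu)\Div u^* .
\end{equation}
The first two identities hold for any $c$, and $c=1$ gives the Poisson kernel of the incompressible Stokes system. The value of $c$ in~\eqref{eq:pair} is chosen to give the third.

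Every second derivative of $\Gamma$ has zero integral over each plane $y=\text{const}>0$. For $\partial_y^2\Gamma=\partial_yG$ this follows from the normalization of $G$. The others are tangential derivatives of functions that are $O(|X|^{1-d})$. Hence, for $y>0$,
\begin{equation}\label{eq:planes}
\int u^*\,dX'=e_j,\qquad\int S^*e_d\,dX'=\mu\,\partial_y\!\int u^*\,dX'+e_d\int q^*\,dX'=0 .
\end{equation}

\subsection{The velocity gradient at the wall}

\begin{prop}\label{prop:wall}
For $e^{-N}\le r\le r_0/2$ and $j=1,\dots,d$,
\begin{equation}\label{eq:wall}
b_j(r)=\kappa_j\int_{B_{r_0}^+\setminus B_r^+}P(\hat\rho)\,\partial_jG\,dX+O(D),
\end{equation}
where
\[
\kappa_j=\frac{2}{\lambda+3\mu}\quad(j<d),\qquad\kappa_d=\frac{2\mu}{(\lambda+2\mu)(\lambda+3\mu)} .
\]
\end{prop}

\begin{proof}
Define $\hat q$ and $\hat S$ from $(\hat\rho,\hat u)$ by~\eqref{eq:q}, and write $b=b(r)$. Let $\chi$ be a smooth radial function with $\chi=0$ for $|X|\le1/2$ and $\chi=1$ for $|X|\ge1$. Set $\chi_r=\chi(\cdot/r)$ and $\zeta=\chi_r(1-\chi_{r_0})$. All volume integrals below are over $B_{r_0}^+$.

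We test~\eqref{eq:stokes} with $(\zeta u^*)\circ\Psi^{-1}\in H^1_0(\Omega)$. Since $\nabla\Psi=I+O(|X|)$, we obtain from~\eqref{eq:F} that
\[
\Big|\int\hat S:\nabla(\zeta u^*)\Big|\lesssim\int_{|X|>r/2}|(\nabla^2v)\circ\Psi|\,|X|^{1-d}+\int F\,|X|^{-d}\lesssim D .
\]
In the last integral we summed~\eqref{eq:F} over dyadic radii. On the other hand, $\int S^*:\nabla(\zeta\hat u)=0$ by~\eqref{eq:pairprop}. Subtraction gives the reciprocity relation
\begin{equation}\label{eq:recip}
\int\zeta\,\big(\hat q\Div u^*-q^*\Div\hat u\big)+\int\big(\hat S^Tu^*-(S^*)^T\hat u\big)\cdot\nabla\zeta=O(D).
\end{equation}
By the constraint~\eqref{eq:q} and by~\eqref{eq:pairprop}, the velocity cancels from the first integrand:
\begin{equation}\label{eq:cancel}
\hat q\Div u^*-q^*\Div\hat u=-(1-c)\,P(\hat\rho)\,\partial_jG .
\end{equation}

Consider the second integral in~\eqref{eq:recip}. The shell $r_0/2<|X|<r_0$ contributes $O(D)$. In the shell $r/2<|X|<r$, we replace $\hat u$ by $yb$ and $\hat S$ by the constant matrix
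\[
S_b=\mu\,b\otimes e_d+(\lambda+\mu)\,b_d\,I .
\]
By Lemma~\ref{lem:affine} and $P(\hat\rho)\lesssim1$, this costs $O(D)$. What remains is $\int Z\cdot\nabla\chi_r$, where $Z=S_b^Tu^*-y\,(S^*)^Tb$.

The field $Z$ vanishes on $y=0$ away from the origin, and $|Z|\lesssim|b|\,y|X|^{-d}$. By~\eqref{eq:pairprop},
\[
\Div Z=\big((\lambda+\mu)\Div u^*-q^*\big)b_d=0 .
\]
So $\int Z\cdot\nabla\chi_r$ is the flux of $Z$ through any half-sphere about the origin, which equals its flux through the plane $y=1$. By~\eqref{eq:planes}, this flux is $S_be_d\cdot e_j$. We have shown that
\[
\mu b_j+(\lambda+\mu)b_d\,\delta_{jd}=(1-c)\int\zeta\,P(\hat\rho)\,\partial_jG+O(D).
\]
Replacing $\zeta$ by the indicator function of $B_{r_0}^+\setminus B_r^+$ costs $O(1)$. Since $1-c=2\mu/(\lambda+3\mu)$, this is~\eqref{eq:wall}.
\end{proof}

\begin{rmk}
By Lemma~\ref{lem:affine}, $\mean{\hat q}{r}=(\lambda+\mu)b_d(r)+O(D)$. Formula~\eqref{eq:wall} with $j=d$ therefore gives the boundary value of the total pressure. The coefficient $\kappa_d$ tends to zero in the incompressible limit $\lambda\to\infty$, but it is positive for every finite $\lambda$.
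\end{rmk}

\section{Loss of the density bound}\label{sec:main}

We now couple Proposition~\ref{prop:wall} to the transport of the density. At each scale, the density will be close to a sheared and compressed copy of the initial wedge. We first compute the integral in~\eqref{eq:wall} for such copies.

\subsection{Moments of a deformed wedge}
Let $\theta$ be a profile. For $\alpha\in\R$ and $J>0$, define
\begin{equation}\label{eq:moments}
\theta_{\alpha,J}(X)=J^{-1}\theta(Jx/y-\alpha),\qquad m_j(\alpha,J)=\int_{B_1^+\setminus B_{1/e}^+}P(\theta_{\alpha,J})\,\partial_jG\,dX .
\end{equation}

\begin{lemma}\label{lem:moments}
The functions $m_1$ and $m_d$ are continuous. They are Lipschitz in $\alpha$, uniformly for $J$ in compact subsets of $(0,\infty)$. Moreover,
\[
m_1(0,J)=0\quad\text{and}\quad m_d(0,J)<0\qquad\text{for all }J>0 .
\]
\end{lemma}

\begin{proof}
The integrand in~\eqref{eq:moments} is homogeneous of degree $-d$. Its integral over the shell therefore equals its integral over the unit half-sphere, and also its integral over the plane $y=1$. If $d=3$, integration in the second coordinate turns $G$ into the planar Poisson kernel. In both dimensions,
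\[
m_j(\alpha,J)=\int_\R P\big(J^{-1}\theta(J\xi-\alpha)\big)k_j(\xi)\,d\xi=\int_\R P\big(J^{-1}\theta(\xi)\big)\,k_j\Big(\frac{\xi+\alpha}J\Big)\frac{d\xi}J ,
\]
where
\[
k_1(\xi)=\frac{-2\xi}{\pi(1+\xi^2)^2},\qquad k_d(\xi)=\frac{\xi^2-1}{\pi(1+\xi^2)^2}.
\]
The second expression gives the continuity and the Lipschitz bound, since $k_j,k_j'\in L^1$.

Now let $g(\xi)=P(J^{-1}\theta(J\xi))$. This function is even and $k_1$ is odd, so $m_1(0,J)=0$. Since $\int k_d=0$,
\[
m_d(0,J)=\int_\R\big(g(\xi)-g(1)\big)k_d(\xi)\,d\xi .
\]
The function $g$ is nonincreasing in $|\xi|$, while $k_d$ has the sign of $|\xi|-1$. Hence the integrand is nonpositive. It is negative on a set of positive measure, because $\theta$ is nonconstant on $(0,\infty)$ and $P$ is strictly increasing.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $\rho^w$ be a wedge density, and let $M,T>0$. There is $\varepsilon>0$ such that, whenever
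\[
0\le\rho_0\in L^\infty(\Omega),\qquad\|\rho_0-\rho^w\|_1\le\varepsilon,\qquad\|u_0\|_{H^1}\le M,
\]
every weak solution on $(0,T)$ with data $(\rho_0,u_0)$ satisfies $\|\rho\|_{L^\infty((0,T)\times\Omega)}>M$.
\end{theorem}

\begin{proof}
Let $\theta$ and $\Sigma$ be as in Definition~\ref{def:wedge}. Enlarging $M$ only strengthens the claim, so we assume $M\ge\sup\theta$. Set
\[
J_*=\frac{\inf\theta}{2M},\qquad m_*=\min_{J_*\le J\le2}\big(-m_d(0,J)\big).
\]
By Lemma~\ref{lem:moments}, $m_*>0$. Fix $\tau$ such that
\begin{equation}\label{eq:tau}
\kappa_d\,m_*\,\tau=1+|\log J_*| .
\end{equation}
From now on, constants may also depend on $\rho^w$ and $\tau$.

Let $N_k=2^{2^k}$, and suppose that the theorem is false. Then for each $n$ there is a weak solution with
\begin{equation}\label{eq:contra}
\rho\le M,\qquad\|u_0\|_{H^1}\le M,\qquad\|\rho_0-\rho^w\|_1\le\exp(-4N_{2n}).
\end{equation}
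We omit the index $n$. The symbol $o(1)$ denotes quantities that tend to zero as $n\to\infty$, uniformly in the times and scales under consideration.

\emph{Step 1: choice of the number of scales and of the base point.}
Let $V(t)=1+\|v(t)\|_{H^2}$. By Theorem~\ref{thm:energy}, $\int_0^{T_0}V^2\lesssim1$. For large $n$, the intervals $(\tau/N_k^2,\tau/N_k)$ with $n\le k<2n$ are disjoint and contained in $(0,T_0)$. On one of them, $\int V^2\lesssim1/n$. Let $N$ be the corresponding $N_k$. Splitting the integral at $\tau/N^2$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:Vsmall}
\sqrt N\int_0^{\tau/N}V\,dt\lesssim n^{-1/2}+N^{-1/2}=o(1).
\end{equation}

The function $(\dist(\cdot,\Sigma)+e^{-N})^{-1}$ has $L^2(\Omega)$ norm $O(\sqrt N)$, because $\Sigma$ has codimension two. If $d=2$, this function is the weight in~\eqref{eq:D}. If $d=3$, it bounds, up to a constant, the average of that weight over $X_0\in\Sigma$. In both cases, the average over $X_0\in\Sigma$ of the quantity $D(t)$ in~\eqref{eq:D} is $O(\sqrt N\,V(t))$. By~\eqref{eq:Vsmall}, we can choose $X_0\in\Sigma$ such that
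\begin{equation}\label{eq:Dsmall}
\int_0^{\tau/N}D\,dt=o(1).
\end{equation}
We work in the chart at this point, with times $0\le t\le\tau/N$ and integers $\sqrt N\le k\le N$.

\emph{Step 2: the linear flows.}
Let $b^k(t)$ be the vector $b(e^{-k})$ at time $t$. The flow of the linear field $y\,b^k(t)$ is
\[
\Phi^k_t(X',y)=\big(X'+a^k(t)\,y,\ J^k(t)\,y\big),
\]
where $a^k(t)\in\R^{d-1}$ and $J^k(t)>0$ solve
\begin{equation}\label{eq:ode}
\dot J^k=b^k_d\,J^k,\qquad\dot a^k_i=b^k_i\,J^k\quad(i<d),\qquad J^k(0)=1,\qquad a^k(0)=0 .
\end{equation}
Proposition~\ref{prop:wall} gives $|b^k|\lesssim N+D$, so $\int_0^{\tau/N}|b^k|\,dt\lesssim1$. Hence $|\log J^k|+|a^k|\lesssim1$. In particular, the linear maps $\Phi^k_t$ and their inverses have norm at most a constant $\Lambda$.

\emph{Step 3: the density follows the linear flows.}
We claim that
\begin{equation}\label{eq:follow}
\int_{B_1^+}\big|\hat\rho(t,e^{-k}X)-\theta_{a^k_1(t),J^k(t)}(X)\big|\,dX=o(1).
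\end{equation}
Fix $k$, drop it from the notation, and put $r=e^{-k}$. Define
\[
\sigma(t,X)=J(t)\,\hat\rho(t,r\Phi_tX),\qquad\Theta(X)=\theta(x/y).
\]
Both functions are $O(1)$. By~\eqref{eq:contra}, $r^{-d}\|\rho_0-\rho^w\|_1\le e^{-N}$, and also $r\le e^{-\sqrt N}$. Definition~\ref{def:wedge} therefore gives $\|\sigma(0)-\Theta\|_{L^1(B_{2\Lambda}^+)}=o(1)$.

Since $\Psi$ preserves volume, $(\hat\rho,\hat u)$ satisfies~\eqref{eq:renorm} in the chart. Let $\varphi\in C^1_c(B_{2\Lambda})$ and $\phi(t,X)=\varphi(\Phi_t^{-1}X/r)$, so that $\partial_t\phi+y\,b\cdot\nabla\phi=0$. For $l=1,2$, a change of variables gives $\int\sigma^l\varphi=r^{-d}J^{l-1}\int\hat\rho^{\,l}\phi$, with integrals over $y>0$. From~\eqref{eq:renorm} with $\beta(\rho)=\rho^l$ and from~\eqref{eq:ode},
\[
\frac d{dt}\int\sigma^l\varphi=r^{-d}J^{l-1}\int\hat\rho^{\,l}\Big[(\hat u-y\,b)\cdot\nabla\phi-(l-1)(\Div\hat u-b_d)\,\phi\Big].
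\]
By Lemma~\ref{lem:affine} with $R=2\Lambda^2$, the right-hand side is $O(\|\varphi\|_{C^1}D)$. With~\eqref{eq:Dsmall}, we find for each fixed $\varphi$ that
\[
\int_{B_{2\Lambda}^+}\big(\sigma(t)^l-\Theta^l\big)\varphi=o(1),\qquad l=1,2 .
\]
As $\sigma$ is bounded, this extends to each fixed $\varphi\in L^1(B_{2\Lambda}^+)$. Take $\varphi=\Theta1_{B_\Lambda^+}$ for $l=1$ and $\varphi=1_{B_\Lambda^+}$ for $l=2$. It follows that $\|\sigma(t)-\Theta\|_{L^2(B_\Lambda^+)}=o(1)$. Since $\Phi_t^{-1}B_1^+\subset B_\Lambda^+$ and $J^{-1}\Theta\circ\Phi_t^{-1}=\theta_{a_1,J}$, this proves~\eqref{eq:follow}.

Because $\hat\rho\le M$ and $\theta_{\alpha,J}\ge J^{-1}\inf\theta$, estimate~\eqref{eq:follow} implies, for large $n$, that
\begin{equation}\label{eq:Jlow}
J^k(t)\ge J_* .
\end{equation}

\emph{Step 4: a closed system for the scales.}
We split the integral in~\eqref{eq:wall} into the shells $e^{-i-1}<|X|<e^{-i}$. The region $|X|>e^{-\sqrt N}$ contributes $O(\sqrt N)$. By scaling and~\eqref{eq:follow}, the shell with index $i\ge\sqrt N$ contributes $m_j(a_1^i,J^i)+o(1)$. Hence, for $j\in\{1,d\}$ and a.e.\ $t$,
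\begin{equation}\label{eq:closed}
\Big|b^k_j(t)-\kappa_j\sum_{\sqrt N\le i<k}m_j\big(a^i_1(t),J^i(t)\big)\Big|\le R_n(t),
\end{equation}
where $R_n(t)=o(1)\,N+CD(t)$ does not depend on $k$. By~\eqref{eq:Dsmall}, $\int_0^{\tau/N}R_n\,dt=o(1)$.

\emph{Step 5: the shear vanishes.}
Let $A(t)=\max_k|a^k_1(t)|$. Lemma~\ref{lem:moments} and the bounds of Step~2 give $|m_1(a^i_1,J^i)|\lesssim A$. By~\eqref{eq:ode} and~\eqref{eq:closed},
\[
A(t)\lesssim N\int_0^tA\,ds+o(1).
\]
Since $Nt\le\tau$, Gronwall's lemma gives $A(t)=o(1)$.

\emph{Step 6: the compression continues.}
By Step~5 and Lemma~\ref{lem:moments}, $m_d(a^i_1,J^i)=m_d(0,J^i)+o(1)$. Integrating~\eqref{eq:ode} with the help of~\eqref{eq:closed}, we obtain
\begin{equation}\label{eq:logJ}
\log J^k(t)=\kappa_d\int_0^t\sum_{\sqrt N\le i<k}m_d\big(0,J^i(s)\big)\,ds+o(1).
\end{equation}
Every term of the sum is negative, so $J^k(t)\le2$ for large $n$. Together with~\eqref{eq:Jlow}, this shows that every term is at most $-m_*$. Taking $k=N$ and $t=\tau/N$ in~\eqref{eq:logJ} and using~\eqref{eq:tau}, we conclude that
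\[
\log J^N(\tau/N)\le-\kappa_dm_*\tau\,(1-N^{-1/2})+o(1)=\log J_*-1+o(1).
\]
For large $n$, this contradicts~\eqref{eq:Jlow}.
\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor:main}
Let $\bar\rho,\delta>0$.
\begin{itemize}
\item[(i)] Let $\rho_0$ be a wedge density, for instance $\rho_0=\bar\rho+\delta1_{\mathcal W}$ with $\mathcal W$ as in~\eqref{eq:W}. For every $u_0\in H^1_0$ and every $T>0$, every weak solution on $(0,T)$ has $\rho\notin L^\infty((0,T)\times\Omega)$.
\item[(ii)] The conclusion of (i) holds for all $\rho_0$ in a residual subset of the strictly positive functions in $C(\overline\Omega)$.
\item[(iii)] For all $M,T>0$, there is $\psi\in C_c^\infty(\Omega)$ with $0\le\psi\le1$ and support of arbitrarily small diameter, such that every weak solution on $(0,T)$ with $\rho_0=\bar\rho+\delta\psi$ and $u_0=0$ has $\|\rho\|_{L^\infty((0,T)\times\Omega)}>M$.
\end{itemize}
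\end{corollary}

\begin{proof}
For (i), apply Theorem~\ref{thm:main} with $\rho^w=\rho_0$ and $M$ arbitrarily large. For (iii), choose $\psi\in C_c^\infty(\mathcal W)$ close enough to $1_{\mathcal W}$ in $L^1$.

For (ii), let $\mathcal A_n$ be the set of strictly positive $\rho_0\in C(\overline\Omega)$ for which some $u_0$ with $\|u_0\|_{H^1}\le n$ admits a weak solution on $(0,1/n)$ with $\rho\le n$. It suffices to show that each $\mathcal A_n$ is nowhere dense. Suppose that its closure contains the ball of radius $3\delta'$ about some strictly positive $\rho^*\in C(\overline\Omega)$.

Choose a ball $B$ as in Section~\ref{sec:data}, with centre $X_*$, so small that $|\rho^*-\rho^*(X_*)|\le\delta'$ in $\Omega\cap B$. Let $\rho^w=\rho^*(X_*)+\delta'1_{\mathcal W}$ in $\Omega\cap B$, and $\rho^w=\rho^*$ elsewhere. Then $\rho^w$ is a wedge density and $\|\rho^w-\rho^*\|_\infty\le2\delta'$. Mollifying $\rho^w-\rho^*$ shows that $\rho^w$ is an $L^1$ limit of continuous functions within distance $2\delta'$ of $\rho^*$. It is therefore an $L^1$ limit of elements of $\mathcal A_n$. This contradicts Theorem~\ref{thm:main} with $M=n$ and $T=1/n$.
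\end{proof}

\begin{rmk}
For $P=\rho^\gamma$ with $\gamma>d/2$, weak solutions exist for all the data above~\cite{FNP,Feireisl}. The corollary thus describes solutions that are known to exist. With $u_0=0$, the energy of the examples in (i) and (iii) relative to the state $(\bar\rho,0)$ is as small as we wish. The data in (iii) are at equilibrium near $\partial\Omega$, so they satisfy the compatibility conditions of every order.
\end{rmk}

\section{Conclusions}\label{sec:concl}

We have shown that, under no-slip conditions, the compressible Navier--Stokes equations are not locally solvable in the class of bounded densities, even near equilibrium and even for continuous data. The cause is the total pressure at the wall, which accumulates a contribution from every scale of the density and compresses the fluid there. Some assumption on $\rho_0$ beyond continuity is therefore necessary in any no-slip theory with bounded density.

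Our argument does not give the rate at which the density diverges. It also does not show that a single smooth solution becomes singular in finite time, since the data in Corollary~\ref{cor:main}(iii) depend on $M$. These two questions remain open, as does the sharp modulus of continuity of $\rho_0$ that keeps the density bounded.

\end{document}
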